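\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\id}{\mathrm{id}}
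\newcommand{\wH}{\widetilde{H}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\dbar}{\bar\partial}

\title{Birational cubic fourfolds via rational curves in K\"ahler moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth cubic fourfold determines a point of an orthogonal modular variety, the K\"ahler moduli space of its Kuznetsov component. We prove that the points of two birational cubics are joined by chains of rational curves, either to each other or to cusps. If the lattice of algebraic cycles has rank $2$ and discriminant $d$, the moduli space is a Shimura curve, and a birational map to a non-isomorphic cubic forces this curve to have genus zero. Hence $d<1700$, and $d$ is one of twenty explicit values when $d/2$ is squarefree. In all other discriminants, distinct Fourier--Mukai partners are never birational. The main tool is a positivity theorem for the quantum connection.
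\end{abstract}

\maketitle

\section{Introduction}

Which smooth complex cubic fourfolds are birational to one another? Huybrechts conjectured that \textbf{Fourier--Mukai partners}, meaning cubics with equivalent Kuznetsov components, always are \cite{Huy}. Fan and Lai confirmed this for the very general member of the Hassett divisor $\calC_{20}$ \cite{FL}. Brooke and Marquand confirmed it for $\calC_{44}$, and showed that one smooth surface blowup on each side cannot work in any other discriminant \cite{BM}.

Obstructions have come from the theory of atoms \cite{KKPY}. Related arguments show that the very general cubic of large discriminant is irrational even if it has an associated K3 surface, with an ineffective threshold \cite{OAI}; see also \cite{Gue}. Kemboi and Marquand prove that birational cubics with nongeometric Kuznetsov components are partners, and they report that Baji has announced counterexamples to Huybrechts's conjecture \cite{KM}. To our knowledge, none of this work decides the conjecture in a given Hassett divisor, or explains what is special about $20$ and $44$.

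We give a criterion that applies to every smooth cubic fourfold $X$. Let $A(X)$ be the lattice of Hodge classes in $H^4(X,\bZ)$. Let $\wH(X)$ be the Mukai lattice of the Kuznetsov component \cite{AT}, with Hodge classes $N(X)$ and transcendental part $T(X)$. Write $\Gamma_X$ for the group of isometries of $\wH(X)$ that are the identity on $T(X)$. The \textbf{K\"ahler moduli space} of $X$ is
\[
\calM_X=\Gamma_X\backslash\{[\omega]\in\bP(N(X)_\bC):(\omega,\omega)=0,\ (\omega,\bar\omega)>0\},
\]
and $\overline\calM_X$ is its Baily--Borel compactification. There is a canonical sublattice $A_2\subset N(X)$, whose complement in $\wH(X)$ is the primitive cohomology up to sign. A reflection in $\Gamma_X$ exchanges the two isotropic lines of $A_2\otimes\bC$, so they define one point $p_X\in\calM_X$. Partners have the same K\"ahler moduli space, but they give different points of it. Our main result is the following:

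\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be birational smooth cubic fourfolds. Then at least one of the following holds:
\begin{enumerate}
\item there is a Hodge isometry $\phi:\wH(Y)\to\wH(X)$ such that $\phi(p_Y)$ and $p_X$ are equal or joined by a chain of rational curves in $\overline\calM_X$;
\item $\wH(X)$ is Hodge isometric to the Mukai lattice of a K3 surface, and $p_X$ is joined to a cusp by a chain of rational curves in $\overline\calM_X$.
\end{enumerate}
If $X$ is rational, then (2) holds. In particular, if no rational curve in $\overline\calM_X$ passes through $p_X$, then every smooth cubic fourfold birational to $X$ is isomorphic to $X$.
\end{theorem}

When $A(X)$ has rank $2$ and discriminant $d$, the space $\overline\calM_X$ is a modular or Shimura curve $\overline\calM_d$. The criterion then becomes explicit.

\begin{theorem}\label{thm:rank2}
Let $X$ be a smooth cubic fourfold with $A(X)$ of rank $2$ and discriminant $d$. Suppose that $X$ is birational to a smooth cubic fourfold $Y\not\cong X$. Then $\overline\calM_d$ has genus zero, and $d<1700$. If $d/2$ is squarefree, then either $d\in\{14,26,38,42,62,78\}$, or
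\[
d\in\{20,44,60,68,84,92,110,132,140,156,188,228,372,444\}.
\]
\end{theorem}

The two known cases of the conjecture belong to the series $d=4p$, with $p\equiv5\bmod 6$ prime. Here the very general cubic has exactly one nontrivial partner \cite[Proposition 2.6]{FL}, and $\overline\calM_d$ is a quotient of the Shimura curve of discriminant $2p$. For $d=20$ and $44$ this Shimura curve is itself rational.

\begin{corollary}
If $d\geq1700$, a very general member of $\calC_d$ is birational to none of its nontrivial Fourier--Mukai partners. The same holds for $d=4p$ with $p\equiv 5\bmod 6$ prime and $p\notin\{5,11,17,23,47\}$. For example, Huybrechts's conjecture fails for the very general member of $\calC_{116}$.
\end{corollary}

\begin{remark}
We prove no converse. In the genus zero cases other than $20$ and $44$, including the case $d=36$ raised in \cite{BM}, we do not decide whether partners are birational.
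\end{remark}

As in \cite{KKPY}, we follow one eigenvalue of quantum multiplication through a weak factorisation, using Iritani's blowup formula \cite{Iri23}. We attach to this eigenvalue a period $\omega$, which depends on the quantum parameters. Its limit at the large radius point depends on the direction of approach, and resolving this indeterminacy produces the rational curves.

Two facts are needed for $\omega$ to define a map to $\calM_X$. First, its monodromy must be integral. This is a case of the compatibility between Stokes structures and Orlov's decomposition, predicted by Kontsevich, Sanda--Shamoto and Iritani (see \cite[Remark 1.5]{Iri23}). The computation along the extremal ray is close to \cite{SS}.

Second, $(\omega,\bar\omega)$ must stay positive, and formal decompositions say nothing about this. We deduce it from positivity of the $tt^*$ metric \cite{Her}. Iritani proved that this metric is positive near the large radius limit \cite{Iritt}. We show that it stays positive along the whole Euler flow. The key step is a Hartogs argument, in the spirit of Griffiths's extension theorems for period maps.

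\subsection*{Outline}
In Section~\ref{sec:conn}, we define integrality and polarisation for the quantum connection, and show that both spread out from open sets. In Section~\ref{sec:blowup}, we prove that they hold for every fourfold birational to a cubic. Section~\ref{sec:period} constructs the period and proves Theorem~\ref{thm:main}. We end with the arithmetic needed for Theorem~\ref{thm:rank2} in Section~\ref{sec:shimura}.

\section{The quantum connection}\label{sec:conn}

Throughout this section, $Z$ is a smooth projective variety of dimension $n$. Put $H=H^{\mathrm{even}}(Z,\bC)$, with its Poincar\'e pairing, and let $H^\Hdg$ be the complex span of the Hodge classes. Let $\mu$ act on $H^{2k}$ by $k-n/2$. Let $K$ be $K^0_{\mathrm{top}}(Z)$ modulo torsion, with its unimodular Euler form $\chi$. The letters $C,c,\delta$ denote positive constants that may change from line to line.

\subsection{Flat sections}
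A \textbf{large radius region} is a set
\[
\{-t\alpha+\tau':\ t>t_0,\ \alpha\in\mathcal A,\ \tau'\in\mathcal B\}\subset H,
\]
where $\mathcal A$ is a compact convex set of ample classes and $\mathcal B$ is an open ball about $0$. It is connected, and so is its intersection with $H^\Hdg$. A statement holds \emph{at large radius} if, for all $\mathcal A$ and $\mathcal B$, it holds on this region once $t_0$ is large.

Call $Z$ \textbf{convergent} if, for an ample class $h$ and all $\gamma_i\in H$,
\[
|\langle\gamma_1,\dots,\gamma_k\rangle_{0,k,\beta}|\leq k!\,C^{k+h\cdot\beta}\textstyle\prod\|\gamma_i\|.
\]
By the dimension axiom, the quantum product $\star_\tau$, with Novikov variables set to $1$, is then holomorphic at large radius.

Conversely, let $h$ be an integral nef class with $h+ac_1(Z)$ ample for small $a>0$, and put $\tau=h\log x+\tau'$. If $\star_\tau$ is holomorphic near $(x,\tau')=(0,0)$, then $Z$ is convergent. Indeed, take a monomial of degree $m$ in $x$ and the components of $\tau'$ in $H^{\geq4}$. Its coefficient is a Laurent polynomial of degree $O(m)$ in the exponentials of the $H^2$ components, so Cauchy's estimates and interpolation apply. If $h$ is ample, the coefficient of $x^m$ also has degree $O(m)$ in the $H^{\geq4}$ components, and we may replace $(0,0)$ by any point $(0,\tau^\circ)$.

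Let $Z$ be convergent, and let $U$ be quantum multiplication by the Euler field. The quantum connection is
\[
\nabla_a=\partial_a+z^{-1}a\star_\tau,\qquad\nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu .
\]
Following \cite{Iri09}, each $v\in K_\bC$ gives a flat section
\[
s_v=\calS(\tau,z)v=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1}\,\hG_Z\Ch(v).
\]
Here $\Ch=(2\pi i)^{\deg/2}\mathrm{ch}$, and $L$ is $e^{-\tau/z}$ plus contributions of nonconstant curves. The matrix $L$ is holomorphic for $z\in\bP^1\setminus0$, and $L^{-1}1=1+\tau/z+O(z^{-2})$. We have
\begin{equation}\label{eq:pairing}
(s_v(e^{-\pi i}z),s_w(z))=\chi(v,w).
\end{equation}
For $r>0$, the \textbf{Euler flow} $\tau\mapsto\tau^r$ adds $c_1\log r$ to the $H^2$ component and multiplies the $H^{2k}$ component by $r^{1-k}$. It only rescales $z$:
\begin{equation}\label{eq:flow}
\calS(\tau^r,rz)=r^{-\mu}\calS(\tau,z).
\end{equation}

\subsection{Integrality}
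Let $e_v(\tau,\theta)$ be the limit of $|z|\log\|s_v\|$ as $z\to0$ with $\arg z=\theta\in\bR$. By Perron's theorem this limit exists. Moreover, the subspaces $\{v:e_v\leq\lambda\}$ form a flag in $K_\bC$ that jumps at the numbers $\ell_u(\theta)=-\mathrm{Re}(ue^{-i\theta})$, where $u$ runs over the eigenvalues of $U$ with multiplicity.

By Gronwall's inequality, $e_v$ is locally Lipschitz in $(\tau,\theta)$, uniformly in $v$. So the flags at nearby points refine the flag at $(\tau,\theta)$. We call $\theta$ \emph{generic} if $\ell_u(\theta)$ separates the eigenvalues. We call the flag \textbf{integral} if each step is spanned by a sublattice of $K$ on which $\chi$ is unimodular.

\begin{lemma}\label{lem:integral}
Let $\calU$ be a connected open set on which $\star_\tau$ is holomorphic. If the flag is integral on a nonempty open subset of $\calU\times\bR$, then it is integral on all of $\calU\times\bR$. In that case, for generic $\theta$ there is a decomposition $K=\bigoplus_uK_u$ such that $e_v\leq\ell_u$ on $[\theta,\theta+\pi]$ for $v\in K_u$.
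\end{lemma}
\begin{proof}
Suppose that the flag $F$ at $(\tau,\theta)$ is integral, with $\theta$ generic. By \eqref{eq:pairing}, $\chi(v,w)=0$ whenever $e_v(\theta)+e_w(\theta+\pi)<0$. Comparing dimensions, the flag at $\theta+\pi$ consists of the right orthogonals of the steps of $F$. Put $K_u=K\cap F_{\leq u}\cap F_{<u}^\perp$. Unimodularity gives $K=\bigoplus K_u$, and $\chi$ is block triangular with unimodular diagonal blocks.

For $v\in K_u$ we have $e_v\leq\ell_u$ near $\theta$ and near $\theta+\pi$. The Phragm\'en--Lindel\"of principle, applied to $e^{u/z}s_v$ on a slightly smaller sector, extends this to $[\theta,\theta+\pi]$. By dimension, the steps of every flag in this interval are spanned by sums of the $K_u$, so these flags are integral. The same argument works on $[\theta-\pi,\theta]$, and repeating it gives all directions.

Let $\calU^\circ$ be the connected dense open set where the number of distinct eigenvalues is maximal. On $\calU^\circ$ the flag in a generic direction is locally constant, so integrality is an open and closed condition. The flags at other points are coarsenings of these.
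\end{proof}

\subsection{Polarisation}
In this subsection, parameters and vectors lie in $H^\Hdg$. Using complex conjugation on $K\otimes\bC$, define a sesquilinear form on the circle $|z|=\rho$ by
\[
J(z)(a,b)=\chi\big(\overline{\calS(e^{-\pi i}z)^{-1}a},\ \calS(z)^{-1}b\big).
\]
It is single-valued, since the monodromy is real and preserves $\chi$.

\begin{definition}
The connection at $\tau$ is \textbf{polarised at radius} $\rho$ if $J(z)=P(-z)^*P(z)$ on $|z|=\rho$, for a matrix $P$ that is holomorphic and invertible on the closed disc.
\end{definition}

In the language of \cite{Her,HS}, the rescaled TERP structure is pure and polarised. The matrix $P$ is unique up to a constant unitary factor. By Birkhoff factorisation, the condition is open in $J$. It passes to tensor products, direct sums and summands. Adding $u\in H^0$ to $\tau$ multiplies $P$ by $e^{-\bar uz/\rho^2}$.

Where a flat family is polarised, $P$ defines a harmonic bundle with Higgs field $\vartheta=\rho^{-1}d\tau\star$ \cite{Her}. For fixed $z$ on the circle, the $s_v$ are its flat sections, with norm $\|Ps_v\|$. We use two standard facts \cite{Sim90,Sim92}.
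\begin{itemize}
\item[(H1)] The logarithm of the norm of a flat section is plurisubharmonic, and its derivative is bounded by $C\|\vartheta\|$. The same holds for the dual bundle.
\item[(H2)] If the eigenvalues of $\vartheta$ are bounded by $m$ on a unit disc, then $\|\vartheta\|\leq C(1+m)$ at the centre, with $C$ depending only on the rank.
\end{itemize}

The next lemma is a uniform version of a result in \cite{Iritt}.

\begin{lemma}\label{lem:large}
At large radius, the connection is polarised at radius $1$. Moreover $P=P_0t^{-\mu}$, with $P_0^{\pm1}$ bounded as $t\to\infty$.
\end{lemma}
\begin{proof}
We may drop the $H^0$ component of $\tau$. Conjugation by $t^{-\mu}$ divides an operator that raises $\mu$ by $j$ by $t^j$, and the quantum corrections are $O(e^{-ct})$. So $J(z)(t^\mu a,t^\mu b)$ converges, uniformly with its derivatives in $z$, to
\[
J_\alpha(z)(a,b)=(-1)^k(-z)^{n-2k}\int_Ze^{-2\alpha/z}\,\bar a\,b\qquad(a\in H^{2k}).
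\]
By the Hodge--Riemann relations, the Lefschetz decomposition splits $J_\alpha$ into positive multiples of symmetric powers of
\[
\begin{pmatrix}2&-z\\z^{-1}&0\end{pmatrix}=P_1(-z)^*P_1(z),\qquad P_1=\frac1{\sqrt2}\begin{pmatrix}2&-z\\0&1\end{pmatrix}.
\]
The result follows from openness and the compactness of $\mathcal A$.
\end{proof}

\begin{proposition}\label{prop:hartogs}
Let $\calU\subset H^\Hdg$ be connected and open, and suppose that every $\tau\in\calU$ is polarised at radius $1$. If the points of a nonempty open subset are polarised at all radii $\rho\leq1$, then so are all points of $\calU$.
\end{proposition}
\begin{proof}
Let $\Omega\subset\calU\times\bC^*$ be the set of $(\tau,r)$ such that $\tau$ is polarised at radius $1/|r|$. This is the polarised locus of the flat family obtained by substituting $z/r$ for $z$. By (H1), the locally defined function
\[
\varphi=\max_{|z|=1}\ \log\max\big(\|P\calS\|,\|(P\calS)^{-1}\|\big)
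\]
is plurisubharmonic on $\Omega$.

Suppose that $\varphi$ is bounded along a sequence in $\Omega$ that converges in $\calU\times\bC^*$. Then $P^{\pm1}$ are bounded on the circle, hence on the disc. The form $J$ extends holomorphically to $\bC^*$, and the formula $P(z)=(P(-1/\bar z)^*)^{-1}J(z)$ extends $P$ to $\bC$ with locally uniform bounds. By Montel's theorem the limit point lies in $\Omega$. So $\varphi\to\infty$ at the boundary, and $\Omega$ is locally pseudoconvex in $\calU\times\bC^*$.

The set $\Omega$ is invariant under rotation of $r$ and contains $\calU\times\{|r|=1\}$. Let $R(\tau)$ be the largest $R\leq\infty$ with $\{\tau\}\times[1,R)\subset\Omega$. By Hartogs's theorem, $-\log R$ is plurisubharmonic or identically $-\infty$. It equals $-\infty$ on an open set, so it does everywhere.
\end{proof}

We will also perturb the holomorphic structure on the disc. We say that $(\dbar-A,J)$ is polarised if $J=P(-z)^*P(z)$ for an invertible $P$ with $\dbar P=-PA$.

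\begin{lemma}\label{lem:perturb}
There is an $\eta>0$, depending only on the rank, with the following property. If $P$ polarises $(\dbar-A_1,J)$ and $\rho\sup\|P(A_2-A_1)P^{-1}\|<\eta$, then $(\dbar-A_2,J)$ is polarised by $FP$, for some $F$ with $\|F^{\pm1}\|\leq2$.
\end{lemma}
\begin{proof}
Rescale to $\rho=1$. We need $\dbar F=-Fa$, with $a=P(A_2-A_1)P^{-1}$, and $F(-z)^*F(z)=\id$ on the circle. Extend the equation to $\bP^1$ so that it is invariant under $F\mapsto F^\dagger=(F(-1/\bar z)^*)^{-1}$. For small $\eta$, iterating the Cauchy transform gives a continuous solution close to the identity. Solutions are unique up to a constant left factor, so $F^\dagger=BF$ with $B$ Hermitian and close to the identity. Replace $F$ by $B^{1/2}F$.
\end{proof}

\begin{definition}
We call $Z$ \textbf{good} if it is convergent and, at large radius, all flags are integral and all $\tau\in H^\Hdg$ are polarised at all radii $\rho\leq1$.
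\end{definition}

\section{Blowups along surfaces}\label{sec:blowup}

In this section, we prove the following:

\begin{theorem}\label{thm:good}
Let $S\subset Z$ be a good smooth subvariety of codimension $2$. Then $\Bl_SZ$ is good if and only if $Z$ is good. Also, if $W$ is good, then so is $\bP^1\times W$.
\end{theorem}

We treat both statements together. Write $(Z';W_1,W_2)$ for $(\Bl_SZ;Z,S)$ or $(\bP^1\times W;W,W)$. Primed symbols refer to $Z'$, and unprimed symbols to the direct sum over $W_1$ and $W_2$. Section~\ref{sub:compare} makes the formal decomposition analytic, Section~\ref{sub:pol} transfers the polarisation, and Section~\ref{sub:cubics} applies the theorem to cubics.

\subsection{Comparing the connections}\label{sub:compare}
Fix an integral ample class $h$ on $Z$ or $W$, and use the same letter for its pullbacks. On $Z'$ we take the parameter $h\log x+\tau'$, and we write $b=(x,\tau')$. Let $q$ be the Novikov variable of a contracted line. We set $q=1$ unless stated otherwise.

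By \cite[Theorem 5.18]{Iri23} and \cite[Theorem 5.1]{IK}, there are an invertible formal change of variables $\tau'\mapsto(\tau_1(b),\tau_2(b))$ and an invertible power series
\[
\Psi\in\mathrm{Hom}(H',H)[[b,z]]
\]
that identify the connection and pairing of $Z'$ with those of the $W_i$ at $h\log x+\tau_i(b)$. Their values $\tau_i^\circ$ and $\Psi^\circ$ at $b=0$ are homogeneous when $q$ is restored, and the $\tau_i^\circ$ are algebraic classes.

For the blowup $\pi:Z'\to Z$, let $j:E\to Z'$ be the exceptional divisor, $p:E\to S$ the projection, and $\mathcal N$ the normal bundle of $S$. Then
\begin{equation}\label{eq:initial}
\begin{gathered}
\tau_1^\circ=O(q^{-1}),\qquad\tau_2^\circ=-q+(\pi i-\log q)c_1(\mathcal N)+O(q^{-1}),\\
\Psi^\circ(\pi^*a+j_*p^*\gamma)=(a,\pm i\gamma)+O(q^{-1}).
\end{gathered}
\end{equation}
For the product, $\tau_i^\circ=\pm2\sqrt q+O(q^{-1/2})$, and to leading order $\Psi^\circ$ is the diagonalisation for $\bP^1$ tensored with the identity.

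Let $u_1\neq u_2$ be the $H^0$ components of the $\tau_i^\circ$; they are real. Let $\calS_0'$ and $\calS_0$ be the fundamental solutions at $b=0$, with the factor $x^{-h/z}$ removed. At $b=0$, the connection of $W_i$ is regular singular up to the factor $e^{-u_i/z}$. By the Hukuhara--Turrittin theorem, $\Psi^\circ$ is the asymptotic expansion of a unique horizontal isomorphism $\Psi_k$ on the sector $|\arg z-\theta_k|<\pi$, where $\theta_k=k\pi-\pi/2$. Put $g_k=\calS_0^{-1}\Psi_k\calS_0':K'_\bC\to K_\bC$.

\begin{lemma}\label{lem:orlov}
Up to a sign on each summand, $g_0^{-1}$ is Orlov's isomorphism. That is, it sends $(v_1,v_2)$ to $\pi^*v_1+j_*p^*v_2$ for the blowup, and it is given by two consecutive line bundles on $\bP^1$ for the product.
\end{lemma}
\begin{proof}
Restore $q$. The map $g_0$ does not depend on $q$, so we can compute it from leading terms as $q\to\infty$ with $z$ fixed. For the product, this reduces the claim to $\bP^1$, where it is proved in \cite[Section 5]{GGI}.

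For the blowup, put $\xi=-[E]$ and $w=q/z$. At $b=0$ we have $\xi\star=\xi+qR$, where $R=j_*p^*p_*j^*$. Note that $-R$ is the projection onto $j_*p^*H(S)$. So $s_v=(2\pi)^{-n/2}z^{-\mu}z^{\pi^*c_1}\psi(w)$, where $\psi$ is determined by
\begin{equation}\label{eq:ode}
w\partial_w\psi+(\xi+wR)\psi=0,\qquad\psi=w^{-\xi}\,\hG_{Z'}\Ch(v)+o(1)\quad(w\to0).
\end{equation}
Let $\nu_1,\nu_2$ be the Chern roots of $\mathcal N$, and put $G(y)=\prod_i\Gamma(1+y+\nu_i)$. For an $H(S)$-valued function $f$, define
\[
I(f)=\frac1{2\pi i}\int_{\mathrm{Re}\,y=1/2}w^{-y}\,j_*\Big(\frac{p^*f(y)}{y-\xi}\Big)\,dy .
\]
Suppose that $(y+1)f(y+1)=-f(y)\prod_i(y+1+\nu_i)$. Since $p_*(y-\xi)^{-1}=\prod_i(y+\nu_i)^{-1}$, shifting the contour shows that the operator in \eqref{eq:ode} sends $I(f)$ to $-j_*p^*\mathrm{Res}_{y=0}f$. Hence, for $a=\hG_Z\Ch(v_1)$ and $\gamma=\hG_S\Ch(v_2)$, the functions
\[
\psi_1=\pi^*a+I\Big(\Gamma(-y)\frac{G(y)}{G(0)}\,a|_S\Big),\qquad\psi_2=2\pi i\,I\Big(e^{\pi iy}\frac{G(y)}{\Gamma(1+y)}\,\gamma\Big)
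\]
solve the differential equation.

The residues near $y=0$ give their leading terms as $w\to0$:
\[
w^{-\xi}\,\Gamma(1-\xi)\frac{G(\xi)}{G(0)}\,\pi^*a,\qquad2\pi i\,w^{-\xi}j_*\Big(e^{\pi i\xi}\frac{G(\xi)}{\Gamma(1+\xi)}\,p^*\gamma\Big).
\]
In the first expression, a product $\xi\cdot\beta$ with $\beta$ defined on $E$ means $-j_*\beta$. By the blowup formula for characteristic classes, $\hG_{Z'}=\pi^*\hG_Z\,\Gamma(1-\xi)G(\xi)/G(0)$. By Grothendieck--Riemann--Roch,
\[
\Ch(j_*p^*v_2)=2\pi i\,j_*\Big(\frac{e^{\pi i\xi}\,p^*\Ch(v_2)}{\Gamma(1+\xi)\Gamma(1-\xi)}\Big).
\]
So $\psi_1$ and $\psi_2$ are the solutions attached to $\pi^*v_1$ and $j_*p^*v_2$.

Now let $w\to\infty$. The first integral converges for $|\arg w|<3\pi/2$, so there $\psi_1=\pi^*a+O(|w|^{-1/2})$. In the second, Stirling's formula gives
\[
\frac{G(y)}{\Gamma(1+y)(y-\xi)}=\Gamma(y+c_1(\mathcal N))(1+O(1/y)).
\]
Putting $w'=e^{-\pi i}w$, the saddle point method yields
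\[
\psi_2=2\pi i\,e^{w}\big(j_*p^*(w'^{\,c_1(\mathcal N)}\gamma)+o(1)\big).
\]
This holds for $|\arg w'|<\pi/2$, where the solution is recessive, and therefore for $|\arg w'|<3\pi/2$. Both estimates are thus valid on the sector of $\Psi_0$. Comparing them with \eqref{eq:initial} gives $\Psi_0s_{\pi^*v_1}=s_{v_1}$ and $\Psi_0s_{j_*p^*v_2}=\pm s_{v_2}$.
\end{proof}

Since $\Psi^\circ$ preserves the pairings, uniqueness of the lifts gives $\chi(g_{k-1}v,g_kw)=\chi'(v,w)$. So every $g_k$ is integral. The lifts $\Psi_0$ and $\Psi_1$ have the same expansion along $\arg z=0$. Hence $g_1=(1+\sigma)g_0$, where $\sigma$ is the off-diagonal block for which $\calS_0\sigma\calS_0^{-1}$ decays exponentially on this ray.

Choose a smooth function $\kappa(\theta)$ that rises from $0$ to $1$ near $\theta=0$. Put $g(\theta)=(1+\kappa(\theta)\sigma)g_0$ on $[\theta_0,\theta_1]$, and extend $g$ to $\bR$ by the rule
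\begin{equation}\label{eq:g}
\chi(g(\theta-\pi)v,g(\theta)w)=\chi'(v,w).
\end{equation}
Then $\Theta_0=\calS_0\,g(\arg z)\,\calS_0'^{-1}$ interpolates between the $\Psi_k$. It is single-valued, smooth and invertible on $\bC$, has Taylor series $\Psi^\circ$, and commutes with $h$.

We record three properties of $A_0=\dbar\Theta_0\cdot\Theta_0^{-1}$.
\begin{itemize}
\item It is supported near the real axis, where it is the exponentially decaying off-diagonal block.
\item It is $O(e^{-c/|z|})$, and so are its derivatives.
\item It does not lower $\mu$. Indeed, $\calS_0$ and all the $g_k$ respect the filtration by cohomological degree, where for the product we use the degree on $W$.
\end{itemize}

\begin{lemma}\label{lem:analytic}
The variety $Z'$ is convergent if and only if $W_1$ and $W_2$ are. In that case, the change of variables is a local biholomorphism that respects the Hodge loci. There is also an invertible $\Theta(b,z)$, holomorphic in $b$ near $0$ and smooth in $z$, with Taylor series $\Psi$ in $z$, such that
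\begin{equation}\label{eq:compare}
\Theta\,\calS'=\calS\,g(\arg z).
\end{equation}
\end{lemma}
\begin{proof}
Write $\calS=Mx^{-h/z}\calS_0$ and $\calS'=M'x^{-h/z}\calS_0'$, first as formal series in $b$. Then $M=M'=\id$ at $b=0$ and at $z=\infty$. The differential equations in $b$ show that the Taylor coefficients of degree $k$ in $b$ are polynomials of degree $O(k)$ in $1/z$. They also give
\begin{equation}\label{eq:birkhoff}
M\Psi^\circ=\Psi M'.
\end{equation}
This is a formal Birkhoff factorisation, so each of $M$ and $M'$ determines the other.

Suppose that the $W_i$ are convergent, and use $(x,\tau_i-\tau_i^\circ)$ as the coordinates $b$. Then $M$ is holomorphic. It intertwines two connections with double poles at $z=0$, so it has bounded exponential type in $1/z$. Its coefficient of $z^{-m}$ is therefore at most $C^m/m!$, and it vanishes at $b=0$ to order at least $\delta m$. The same holds for $M^{-1}$, and the Schwarz lemma gives
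\begin{equation}\label{eq:type}
\|M^{\pm1}-\id\|\leq\exp(C|b|^\delta/|z|)-1 .
\end{equation}

For small $b$, it follows that $MA_0M^{-1}$ is smooth across $z=0$ and holomorphic in $b$. Solve $\dbar F=MA_0M^{-1}F$ on a disc, holomorphically in $b$, with $F=\Theta_0$ at $b=0$. Then $F^{-1}M\Theta_0$ is holomorphic on the punctured disc and equals $\id$ at $b=0$. For small $b$ it has a Birkhoff factorisation $F_+F_-$, with $F_+$ holomorphic on the disc and $F_-(\infty)=\id$.

Put $\Theta=FF_+$, so that $M\Theta_0=\Theta F_-$. Each Taylor coefficient of $F_-$ in $b$ has polynomial growth at $z=0$, so it is a polynomial in $1/z$. Comparing with \eqref{eq:birkhoff}, we find that $F_-=M'$ and that $\Theta$ expands to $\Psi$. The $1/z$ coefficient of $M'$ recovers $\tau'$. Hence the change of variables converges, and so does the quantum product of $Z'$. The converse is the same argument, applied to $M'\Theta_0^{-1}$.

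Equation \eqref{eq:compare} is now immediate. All the data commute with the Hodge group, so the change of variables respects its fixed loci.
\end{proof}

For small $a>0$, the class $h+ac_1(Z')$ is ample. If $|\tau'|<|x|$ and $a\leq1/\dim Z'$, the Euler flow with $r=|x|^a$ carries $b$ into a large radius region of $Z'$, arbitrarily deep as $x\to0$. The points $h\log x+\tau_i(b)$ already lie in large radius regions of the $W_i$.

By \eqref{eq:compare}, $g_0$ identifies the flag of $Z'$ with the sum of the flags of the $W_i$, for $\theta$ near $\theta_0$. By Lemma~\ref{lem:orlov}, it makes $\chi'$ block triangular, with the Euler forms of the $W_i$ on the diagonal. So one flag is integral if and only if the other two are. Lemma~\ref{lem:integral} now proves the integrality part of Theorem~\ref{thm:good}, in both directions.

\subsection{Transferring the polarisation}\label{sub:pol}
We restrict to Hodge classes and to $|\tau'|<|x|$, and we put $t=-\log|x|$. Let $\calE'$ be the connection of $Z'$. Let $\calE$ be the sum of the connections of the $W_i$ at $h\log x+\tau_i(b)-u_i$.

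Put $D=\mathrm{diag}(e^{-u_iz/\rho^2})$. By \eqref{eq:g} and \eqref{eq:compare}, the map $D\Theta$ identifies the forms $J$ of $\calE'$ and $\calE$ on $|z|=\rho$. In this frame,
\[
\calE=(\dbar,J),\qquad\calE'=(\dbar-A,J),\qquad A=DMA_0M^{-1}D^{-1}.
\]
Since $\mathrm{Re}(z)$ and $\mathrm{Re}(1/z)$ have the same sign, conjugation by $D$ shrinks the decaying block. So \eqref{eq:type} gives, for $|z|\leq\rho\leq1$,
\begin{equation}\label{eq:A}
\|A\|\leq Ce^{-c/|z|},\qquad\|A-DA_0D^{-1}\|\leq C|x|^\delta .
\end{equation}

\begin{lemma}\label{lem:ranges}
There is a constant $\rho_1>0$ such that the following hold for small $x$.
\begin{enumerate}
\item $\calE$ is polarised for $t^{-1/2}\leq\rho\leq1$, and $\calE'$ is polarised for $t^{-1/2}\leq\rho\leq\rho_1$.
\item If one of $\calE,\calE'$ is polarised for all small $x$ and all $\rho\leq1$, then the other is polarised for $\rho\leq t^{-1/2}$.
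\item At $\tau'=0$, $\calE'$ is polarised for $\rho_1\leq\rho\leq|x|^{-a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:flow}, passing from radius $\rho$ to radius $1$ replaces the class $th$ by $th+c_1\log\rho$. So Lemma~\ref{lem:large} polarises $\calE$ by $P=P_0(t/\rho)^{-\mu}$, with $P_0^{\pm1}$ bounded. Since $A_0$ does not lower $\mu$, \eqref{eq:A} gives
\[
\|PAP^{-1}\|\leq Ce^{-c/\rho}+Ct^C|x|^\delta .
\]
Now apply Lemma~\ref{lem:perturb}.

(2) Fix a large integer $k$, and put $b_0=\rho^kb$. At $b_0$, the class is $(t+k|\log\rho|)h+c_1\log\rho$, so Lemma~\ref{lem:large} polarises $\calE$ at radius $\rho$. Since $t\leq\rho^{-2}$, we have $\|P(b_0)^{\pm1}\|\leq\rho^{-C}$. By \eqref{eq:A} and Lemma~\ref{lem:perturb}, the same holds for $\calE'$ at $b_0$.

Now take whichever family is assumed polarised, and follow it along $e^sb$ for $k\log\rho\leq s\leq0$. The Higgs field in the direction $\partial_s$ is $1/\rho$ times an operator that is nilpotent at $b=0$. Its eigenvalues are therefore $O(|e^sx|^\delta/\rho)$. By (H1) and (H2), the norms of flat sections change along the path by a factor of at most $\rho^{-C}\exp(C|x|^\delta/\rho)$.

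In our frame, parallel transport along the path is $M(b)\rho^{kh/z}M(b_0)^{-1}$ for both families. By \eqref{eq:type}, it obeys the same bound on the circle. Thus
\[
\|P(b)^{\pm1}\|\leq\rho^{-C}\exp(C|x|^\delta/\rho)
\]
on the circle. This persists inside the disc up to a constant, because $\dbar P$ is $0$ or $-PA$, with $A$ small. For small $x$ we get $\|PAP^{-1}\|\leq\rho^{-C}e^{-c/2\rho}$, and Lemma~\ref{lem:perturb} applies.

(3) For the product, $\calE'$ is the tensor product of the connections of $\bP^1$ and $W$. The first is polarised at every radius \cite{Sab,Iritt}, and Lemma~\ref{lem:large} applies to the second.

For the blowup, pass to radius $1$, so that $q=1/\rho\leq1/\rho_1$. Curves that are not contracted contribute $O(|x|^\delta)$ to $L$. The contracted ones contribute a bounded factor that does not lower $\mu$, and whose degree-preserving part is $e^{-qR/z}$. Rescale by $t^{-\mu}$ as in Lemma~\ref{lem:large}. Along any sequence with $x\to0$, a subsequence of the forms $J$ converges to the form attached to
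\[
e^{-qR/z}e^{\alpha/z}z^{-\mu},\qquad\alpha=h+a'c_1(Z'),\quad0\leq a'\leq a,
\]
where $q=0$ or $a'=0$. If $a'>0$, the limit is $J_\alpha$ with $\alpha$ ample. If $a'=0$, it is the sum of the forms $J_h$ of $Z$ and of $S$, the latter shifted by $-q\in H^0$. Each limit is polarised, and we conclude by openness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Only the polarisation remains. Suppose that the $W_i$ are good. By Lemma~\ref{lem:ranges}, and openness on the compact range in (3), there are open sets of points $b$, with $x$ arbitrarily small, at which $\calE'$ is polarised for all $\rho\leq|x|^{-a}$. The Euler flow turns them into open sets at large radius that are polarised for all $\rho\leq1$. Lemma~\ref{lem:large} and Proposition~\ref{prop:hartogs} show that $Z'$ is good.

Conversely, suppose that $Z'$ is good. By (1) and (2), $\calE$ is polarised for all $\rho\leq1$, and so is its summand from $W_1$. The parameters $h\log x+\tau_1(b)$ fill out open sets, so Proposition~\ref{prop:hartogs} applies again.
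\end{proof}

\subsection{Fourfolds birational to cubics}\label{sub:cubics}

\begin{lemma}\label{lem:factor}
Any two birational smooth projective fourfolds are connected by blowups and blowdowns along smooth surfaces, through projective varieties.
\end{lemma}
\begin{proof}
By weak factorisation \cite{AKMW}, it suffices to connect $Z$ to $\Bl_BZ$ when $B$ is a curve or a point. Choose a smooth $B'\supset B$ of dimension one more; a general complete intersection of high degree will do. The blowup of $\Bl_BZ$ along the strict transform of $B'$ equals the blowup of $\Bl_{B'}Z$ along the preimage of $B$, and this preimage is a smooth surface. This settles curves, and then points.
\end{proof}

\begin{corollary}\label{cor:good}
Smooth projective surfaces are good. So is every smooth projective fourfold that is rational or birational to a smooth cubic.
\end{corollary}
\begin{proof}
First let $Z$ have dimension at most $2$ and nef canonical class. There are no quantum corrections, and $U$ has one eigenvalue, so only the polarisation needs checking. After the Euler flow and removal of the $H^0$ component, $J$ differs from $J_\alpha$ by a bounded term in the point class. Here $\alpha=t\alpha_0+|\log\rho|K_Z+O(1)$, with $\alpha_0\in\mathcal A$. The top power of $\alpha$ tends to infinity with $t$, uniformly in $\rho$. For a surface, the Hodge index theorem lets us move $\alpha$ to a fixed ray by a real isometry. So the proof of Lemma~\ref{lem:large} applies uniformly, and $Z$ is good.

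Theorem~\ref{thm:good} now covers $\bP^1$ and its product with any curve, hence all surfaces. It also covers $(\bP^1)^4$. By Lemma~\ref{lem:factor}, goodness is a birational invariant of fourfolds.

It remains to treat a smooth cubic $X$. The Fermat cubic $X_F$ is rational, hence good, and $A(X_F)$ has rank $21$. Convergence and integrality are deformation invariant, so they hold for $X$. Choose a real isometry of primitive cohomology that carries the primitive part of $A(X)_\bR$ into $A(X_F)_\bR$, and extend it by the identity on powers of the hyperplane class. It preserves $\hG$ and the real structure. It also preserves Gromov--Witten invariants, because the monodromy group is Zariski dense in the orthogonal group \cite{Bea}. So the Hodge part of the connection of $X$ is an orthogonal real summand of that of $X_F$, and it is polarised.
\end{proof}

\section{The period of a K3 eigenvalue}\label{sec:period}

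In this section we prove Theorem~\ref{thm:main}. Throughout, $Z$ is one of the varieties in Corollary~\ref{cor:good}. The orthogonal complement $T(Z)$ of the Hodge classes in $H^{\mathrm{even}}(Z,\bQ)$ then lies in the middle degree.

\subsection{Constructing the period}
We begin with an observation that is closely related to the invariant of \cite{OAI,Gue}.

\begin{lemma}\label{lem:T}
For $\tau\in H^\Hdg$, the generic generalised eigenspaces $T_u$ of $U$ on $T(Z)_\bC$ are constant, and the eigenvalues $u$ are single-valued holomorphic functions. If $\mathrm{ch}(v)\in T_u$ is nonzero, then $e_v=\ell_u$ in every direction.
\end{lemma}
\begin{proof}
Quantum multiplication by Hodge classes preserves $T(Z)_\bC$, and $\mu=0$ there. Flatness gives $\partial_aU=a\star$ on $T(Z)_\bC$. So $U$ commutes with its derivatives, and its generalised eigenspaces are constant. Each $u$ is a normalised trace on $T_u$, and $T_u$ is preserved by $\nabla$.
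\end{proof}

Let $\calU$ be a connected open set of parameters in $H$ or in $H^\Hdg$, and define $\calU^\circ$ as in Lemma~\ref{lem:integral}.

\begin{definition}
A holomorphic eigenvalue $u$ of $U$ is a \textbf{K3 eigenvalue} if it has generic multiplicity $24$, and the equation
\[
z\partial_zy=(z^{-1}(U-u)-\mu)y
\]
has $24$ independent formal solutions $y=\sum_{k\geq-1}y_kz^k$ over the field of meromorphic functions, whose coefficients $y_{-1}$ span a line.
\end{definition}

This is a condition of linear algebra, and it is unchanged by field extension. So it can be tested on any open subset, and it is preserved by $\Psi$. For a K3 surface, the solutions are $e^{(u-\tau)/z}z^{-\mu}a$ with $a\in H$, so the unique eigenvalue is a K3 eigenvalue.

\begin{lemma}\label{lem:lattice}
Let $u$ be a K3 eigenvalue at large radius. For $v\in K_u$, the function $e^{u/z}s_v$ has an asymptotic expansion $y_v=\sum_{k\geq-1}y_{v,k}z^k$, locally uniformly on $\calU^\circ$. These expansions form a local system $\Lambda$ of unimodular lattices, with symmetric pairing
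\[
(v,w)=-\chi(v,w)=-(y_v(-z),y_w(z)).
\]
Where the $y_{v,-1}$ are not all zero, we have $y_{v,-1}=(\omega,v)\,\epsilon$ for some $\epsilon\in H$ and an isotropic $\omega\in\Lambda_\bC$. The line $[\omega]$ varies holomorphically.
\end{lemma}
\begin{proof}
On a narrow sector about a generic direction, Sibuya's theorem \cite{Sib} splits the equation into blocks indexed by the eigenvalues. The splitting has an asymptotic expansion that is locally uniform on $\calU^\circ$. The formal solutions span the formal $u$-block, so their Gram matrix is nondegenerate.

Away from a hypersurface, their truncations at order $m$ therefore give a frame of the $u$-block in which the equation has coefficients $O(z^{m-C})$. So there are actual solutions with these expansions, and they span $F_{\leq u}/F_{<u}$. The maximum principle in $\tau$ extends the expansions across the hypersurface.

By Phragm\'en--Lindel\"of, the expansion of $v\in K_u$ is the same throughout $[\theta,\theta+\pi]$. For two overlapping intervals, both lattices $K_u$ project onto the same graded piece at a common generic direction. So $\Lambda$ does not depend on $\theta$, and it is locally constant in $\tau$. The formula for the pairing is \eqref{eq:pairing}.

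Finally, let $v_i$ and $v^i$ be dual bases of $\Lambda$. The tensor $\sum_iy_{v_i}(z)\otimes y_{v^i}(-z)$ represents the projection to the formal block up to sign, so it has no pole. Its $z^{-2}$ coefficient gives $(\omega,\omega)=0$.
\end{proof}

We call $[\omega]$ the \textbf{period} of $u$. For a K3 surface, $\Lambda$ is the Mukai lattice and $\omega=\exp(\pm\tau^{(2)}/2\pi i)$, where $\tau^{(2)}$ is the $H^2$ component of $\tau$.

From now on take $\tau\in H^\Hdg$, and assume that $T_u\neq0$. The flags consist of Hodge substructures of $K_\bQ$, so $\Lambda$ is a local system of Hodge structures. By Lemma~\ref{lem:T}, its monodromy lies in the group $\Gamma$ of isometries that are trivial on the transcendental part. Let $N\subset\Lambda$ be the lattice of Hodge classes. We also assume that $\omega\in N_\bC$, which can be tested on any open set. Define $\calM$ from $N$ and $\Gamma$ as in the introduction.

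\begin{proposition}\label{prop:limit}
At large radius, the period defines a holomorphic map $\Phi$ to $\calM$, away from a proper analytic subset. Consider sequences in a large radius region with $t\to\infty$. Any two limits of $\Phi$ along such sequences are equal or joined by a chain of rational curves in $\overline\calM$.
\end{proposition}
\begin{proof}
Since $Z$ is good, the Hodge part of its connection is polarised at all small radii. In the language of \cite{HS}, it induces a nilpotent orbit. By a theorem of Mochizuki \cite{Moc}, conjectured in \cite{HS}, it is then a mixed TERP structure. This means that each formal block, filtered by order of vanishing at $z=0$, carries a polarised mixed Hodge structure whose weight filtration comes from its monodromy.

For the $u$-block the monodromy is trivial, and the filtration is $\bC\omega\subset\omega^\perp\subset N_\bC$. So this is a pure Hodge structure polarised by $\chi$. Hence $N$ has two positive squares and $(\omega,\bar\omega)>0$, which gives $\Phi$.

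Given two sequences, choose integral ample classes $h_1,\dots,h_m$ whose cone contains the relevant set $\mathcal A$ in its interior. Write $\tau=\sum h_i\log q_i+\tau'$, with $\tau'\in H^\Hdg$ of degree at least $4$. The map $\Phi$ is unchanged by the Euler flow and by shifts in $H^0$. After flowing by $r=t$, both sequences lift to sequences that tend to the origin of a polydisc $\Delta$ with coordinates $(q,\tau')$. The monodromy in $q_i$ tensors $K$ by a line bundle, which fixes $T(Z)$.

The matrix $U$ and the function $u$ are holomorphic on $\Delta$, and the formal solutions can be taken meromorphic on $\Delta$. So $\Phi$ is a locally liftable holomorphic map on the complement of a hypersurface in $\Delta$. Shrink $\Delta$, and make this hypersurface a normal crossing divisor by a sequence $\widetilde\Delta\to\Delta$ of blowups along smooth centres. By Borel's theorem \cite{Bor}, $\Phi$ extends to a holomorphic map $\widetilde\Delta\to\overline\calM$. The fibre over the origin is rationally chain connected, by induction on the number of blowups. Its image contains both limits.
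\end{proof}

We write $[Z,u]$ for the class of these limits modulo chains of rational curves.

\begin{lemma}\label{lem:step}
Let $Z'=\Bl_SZ$ with $S$ of codimension $2$. The K3 eigenvalues of $Z'$ as above correspond bijectively to those of $Z$ together with those of $S$. Corresponding eigenvalues have Hodge isometric lattices $\Lambda$, and their classes agree under this isometry.
\end{lemma}
\begin{proof}
Near $b=0$, the eigenvalues of $Z'$ are those of $Z$ and those of $S$, and the two groups are disjoint. By \eqref{eq:compare} and Lemma~\ref{lem:orlov}, $\Psi$ identifies the formal solutions, the lattices and the periods. By Lemma~\ref{lem:T}, the eigenvalues extend from open sets to whole regions.

Choose a sequence $b\to0$ with $|\tau'|<|x|$ along which the period is defined. It is a large radius sequence for $Z$ and $S$, and it becomes one for $Z'$ after the Euler flow. So the two period maps have a common limit.
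\end{proof}

\subsection{The period of a cubic fourfold}

\begin{proposition}\label{prop:cubic}
A smooth cubic fourfold $X$ has a unique K3 eigenvalue $u$. Its lattice is Hodge isometric to $\wH(X)$, and $[X,u]$ is the class of $p_X$.
\end{proposition}
\begin{proof}
Call $\tau=h\log x$ a \emph{small point}, where $h$ is the hyperplane class. There $U=3h\star$ kills primitive cohomology, and $h$ generates the ring $\bC[h]/(h^5-27xh^2)$. So $U$ has three simple eigenvalues and the eigenvalue $0$, which has multiplicity $24$. Its kernel has dimension $23$.

Let $X_0$ be a general cubic containing two disjoint planes. Its blowup along the planes is the blowup of $\bP^2\times\bP^2$ along a K3 surface \cite{Has}. We apply Lemma~\ref{lem:analytic} with parameters in all of $H$. The common blowup has a K3 eigenvalue on an open set, and this eigenvalue is single-valued because $\dim H=33<48$. It cannot come from a plane, so it comes from $X_0$.

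By deformation invariance, $X$ has a K3 eigenvalue $u$ on its full parameter space, with $\Lambda$ even and unimodular of signature $(4,20)$. The small points lie in $\calU^\circ$, and $u=0$ there.

Suppose that all $y_{v,-1}$ vanished at a small point. Then the $y_{v,0}$ would be killed by $U$, and their Gram matrix shows that they would span a space of dimension $24$. This is impossible. So $u$ restricts to a K3 eigenvalue on $H^\Hdg$, and $\omega$ is defined at the small points.

The primitive lattice $H^4(X,\bZ)_{\mathrm{prim}}$ embeds primitively in $K$, with $\chi$ restricting to the intersection form \cite[Proposition 2.3]{AT}. At a small point its flat sections are constant in $z$. So it lies in $\Lambda$ and is orthogonal to $\omega$. Its complement is even and positive definite, of rank $2$ and determinant $3$, so it is $A_2$. The gluing is unique up to sign, and therefore $\Lambda\cong\wH(X)$, with $[\omega]=p_X$.

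Lastly, the Hodge group preserves the line $[\omega]$ for all $\tau\in H^\Hdg$. It acts on this line by a locally constant character, which is trivial at the small points. Thus $\omega\in N_\bC$ throughout.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Connect $X$ to $Y$, or to $\bP^4$ if $X$ is rational, as in Lemma~\ref{lem:factor}. All the fourfolds and centres are good, by Corollary~\ref{cor:good}. Follow the K3 eigenvalue of $X$ using Lemma~\ref{lem:step}. If it reaches $Y$, it is the K3 eigenvalue of $Y$, and Proposition~\ref{prop:cubic} gives (1). It cannot reach $\bP^4$.

Otherwise it passes, at some blowdown, to a centre $S$. Since $T(X)\neq0$, we have $p_g(S)>0$. Lemma~\ref{lem:step} carries the eigenvalue to the minimal model of $S$, whose connection is classical and has one eigenvalue. Trivial monodromy forces $c_1=0$ in rational cohomology, and the rank is $24$. So this model is a K3 surface. Its period tends to a cusp, which gives (2).

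For the last statement, suppose that no rational curve passes through $p_X$. Then (1) holds with $\phi(p_Y)=p_X$. After composing with an element of $\Gamma_X$, the isometry $\phi$ matches the two copies of $A_2$. It then restricts to a Hodge isometry of primitive cohomology, and $X\cong Y$ by the Torelli theorem \cite{Voi}.
\end{proof}

\section{Shimura curves and discriminants}\label{sec:shimura}

Let $A(X)$ have rank $2$ and discriminant $d=2m$. Then $N=N(X)$ is an even lattice of signature $(2,1)$ and discriminant $d$, and $\Gamma_X$ is the kernel of the action of $\mathrm O(N)$ on $N^\vee/N$. Let $\calO$ be the even Clifford algebra of $N$. It is an order of reduced discriminant $m$ in an indefinite quaternion algebra. It contains $\bZ[\zeta_3]$, the even Clifford algebra of $A_2$.

\begin{lemma}\label{lem:area}
The orbifold $\calM_d$ is the quotient of the upper half plane by a congruence group, and
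\[
\frac{\mathrm{area}(\calM_d)}{2\pi}\ \geq\ \frac m{12}\prod_{p\mid m,\ p\not\equiv1\,(3)}\Big(1-\frac1p\Big).
\]
If $m$ is squarefree, then $\overline\calM_d=X_0^D(M)/w_m$ with $DM=m$. Here the primes $p\equiv2\bmod3$ dividing $m$ divide $D$, and the primes $p\equiv1\bmod3$ dividing $m$ divide $M$.
\end{lemma}
\begin{proof}
Conjugation identifies $\calO^\times/\pm1$ with $\Gamma_X\cap\mathrm{SO}(N)$ \cite{HL}. The group $\Gamma_X$ is generated by this subgroup and the reflection in a root of $A_2$. That reflection exchanges the two half planes, as do units of norm $-1$. So the stabiliser of a half plane contains the norm one group $\calO^1/\pm1$, with index $2$ if $\calO$ has a unit of norm $-1$, and with index $1$ otherwise.

For $p\neq3$, the ring $\bZ_p[\zeta_3]\subset\calO_p$ is \'etale. So every unit of $\bZ_p$ is a norm from $\calO_p$, and for $p\mid m$ the Eichler symbol is $\varepsilon_p=\left(\frac{-3}p\right)$. At $3$, the norms of units have index at most $2$, and a unit of norm $-1$ forces the index to be $1$. The area formula \cite[Chapter 39]{Vo21} now gives
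\[
\frac{\mathrm{area}(\calM_d)}{2\pi}\geq\frac m{12}\prod_{p\mid m}\frac{1-p^{-2}}{1-\varepsilon_p/p},
\]
and this implies the stated bound.

If $m$ is squarefree, then $\calO$ is an Eichler order, and the algebra ramifies exactly where $\varepsilon_p=-1$. Up to sign, the reflection is conjugation by an element of norm $\pm m$. So the extra coset is the Atkin--Lehner involution $w_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank2}]
By Theorem~\ref{thm:main}, a rational curve passes through $p_X$, so $\overline\calM_d$ has genus zero.

We bound its area as in \cite{LMR}. By Zograf's inequality, a genus zero quotient of area at least $32\pi$ satisfies $\lambda_1\cdot\mathrm{area}\leq8\pi$. For congruence groups, $\lambda_1\geq975/4096$ by \cite{KS} and the Jacquet--Langlands correspondence. So $\mathrm{area}/2\pi<16.81$, and Lemma~\ref{lem:area} gives
\[
m\prod_{p\mid m,\ p\not\equiv1\,(3)}(1-1/p)<202 .
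\]
Five primes in this product would make the left side at least $1\cdot2\cdot4\cdot10\cdot16$. With at most four, the product is at least $\frac12\cdot\frac23\cdot\frac45\cdot\frac{10}{11}=\frac8{33}$. Hence $m<834$, and $d<1700$.

Now let $m$ be squarefree, and recall that $m>3$ and $m\not\equiv2\bmod3$. Since the quotient by $w_m$ is rational, $X_0^D(M)$ has genus at most one, or it is hyperelliptic with involution $w_m$. These curves are listed in \cite{Ogg74} for $D=1$, and in \cite{Ogg83,Vo09} for $D>1$. For $D=1$, the congruences in Lemma~\ref{lem:area} leave $m=7,13,19,21,31,39$.

For $D>1$ there are no cusps, so case (1) of Theorem~\ref{thm:main} holds. Thus $p_X$ and $\phi(p_Y)$ are distinct elliptic points of order $3$. If $m$ has $k$ prime factors other than $3$, then $X_0^D(M)$ has $2^k$ such points, and $w_m$ permutes them freely. So $k\geq2$. The curves in the lists that meet these conditions are the following:
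\[
\begin{array}{c|cccccccccccccc}
D&10&22&34&46&55&94&6&6&6&6&6&10&10&22\\
M&1&1&1&1&1&1&7&13&19&31&37&3&7&3\\\hline
d&20&44&68&92&110&188&84&156&228&372&444&60&140&132
\end{array}
\]
These are the fourteen values in the theorem.
\end{proof}

\end{document}
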